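\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Carve}{\texttt{Carve}}
\newcommand{\Grow}{\texttt{Grow}}
\newcommand{\Run}{\texttt{Run}}
\newcommand{\Step}{\texttt{Step}}

\title{Steiner Point Removal with Distortion $o(\log k)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Steiner point removal (SPR) problem asks to replace a weighted graph with $k$ terminals by a minor on the terminals alone, while approximately preserving the distances between them. The best known distortion for general graphs has been $O(\log k)$, both for a single minor \cite{Fil18} and in expectation for a random minor \cite{EGKRTT14}. We improve both bounds. Every graph has a terminal minor with distortion $O(\log k/\log\log\log k)$, and a random terminal minor with expected distortion $O(\sqrt{\log k\cdot\log\log k})$. The second bound is optimal up to a factor of $O(\log\log k)$.
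\end{abstract}

\section{Introduction}
When only a few vertices of a large network are of interest, it is natural to look for a small graph that represents them faithfully. If the small graph is a minor of the network, then it also inherits structural properties such as planarity.

This is the goal of the \emph{Steiner point removal} (SPR) problem. The input is a connected graph $G=(V,E)$ with positive weights $w$, and a set $K\subseteq V$ of $k$ terminals. The output is a weighted minor $M$ of $G$ with vertex set $K$. It has \emph{distortion} $\alpha$ if
$$\forall t,t'\in K,\qquad d_G(t,t')\le d_M(t,t')\le\alpha\cdot d_G(t,t')~.$$
A random minor has \emph{expected distortion} $\alpha$ if the left inequality always holds, and $\E[d_M(t,t')]\le\alpha\cdot d_G(t,t')$ for every pair.

For trees the best distortion is $8$, by the work of Gupta \cite{G01} and of Chan, Xia, Konjevod and Richa \cite{CXKR06}. For general graphs, Kamma, Krauthgamer and Nguyen \cite{KKN15} proved a bound of $O(\log^5k)$. Cheung \cite{Che18} reduced it to $O(\log^2k)$, and Filtser \cite{Fil18,Fil19} to $O(\log k)$, where it has stayed since 2017. In the other direction, Chen and Tan \cite{CT24} proved a lower bound of $\Omega(\sqrt{\log k/\log\log k})$, which Chandrasekaran, Chekuri, Chen and Zhu \cite{CCCZ26} recently raised to $\Omega(\sqrt{\log k})$.

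We show that $\log k$ is not the right answer. Theorem~\ref{thm:main} gives a single minor with distortion $O(\log k/\log\log\log k)$. Theorem~\ref{thm:exp}, which uses the same algorithm with other parameters, gives expected distortion $O(\sqrt{\log k\log\log k})$. This nearly settles the problem for random minors. For a single minor the gap remains large: whether distortion $O(\sqrt{\log k})$, or even $O(\log^{0.99}k)$, is always possible is left open.

\subsection{Related Work}
Englert et al.\ \cite{EGKRTT14} obtained expected distortion $O(\log k)$. The argument of \cite{CT24} draws its bad pair of terminals from a distribution that does not depend on the minor, so their lower bound applies to expected distortion as well.

The guarantee of \cite{EGKRTT14} holds edge by edge, as in the $0$-extension problem. There the best upper bound is $O(\log k/\log\log k)$ \cite{FHRT03}, with clusters that need not be connected. Chen and Zhu \cite{CZ26} recently proved an integrality gap of $\Omega(\log^{1-\epsilon}k)$ for $0$-extension. Thus no edge-by-edge guarantee can yield Theorem~\ref{thm:exp}.

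Chang et al.\ \cite{CCLMST24} achieved constant distortion for graphs excluding a fixed minor. Their shortcut partitions allow a path in the cluster graph to differ from the shortest path, and we use the same freedom on a much larger scale. A square-root tradeoff similar to ours is known for hopsets \cite{BP20}, where the shortcuts need not be disjoint.

\subsection{Technical Ideas}
We rescale the graph so that the distance to the closest terminal is everywhere about one unit. The Steiner vertices are partitioned into clusters of constant diameter, and each cluster is attached to a nearby terminal. The task is to connect the ends of a unit path through few clusters.

Suppose we grow balls with exponential radii as in \cite{KKN15,Fil18}. If $2^h$ balls compete for a unit path, then about $h$ of them meet it. To protect all paths in this way one needs $h\approx\log k$. We protect only a sparse family of paths, called \emph{links}. The clusters are grouped into larger connected \emph{territories}, and when two territories come close we register one link between them. An arbitrary unit path is then rerouted through territories and links. If few territories are near each vertex, then so are few links, and few balls suffice to cover them.

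The territories grow layer by layer, and we must keep too many of them from arriving at one place. Before a set of territories grows, we sample a $2^{-\Theta(h)}$ fraction of it, as in the spanner of Baswana and Sen \cite{BS07}, and let the sample grow first, recursively. The sample covers all crowded places. No territory is sampled more than $O(\log k/h)$ times, so its radius is about $\log k/h$. Balancing this against $h$ gives the square root.

One difficulty remains. A territory of radius $R$ may reach places where the unit is $e^{\Theta(R)}$ times larger. For expected distortion we prevent this by cutting the graph at random distances from the terminals. A single bad path may cross such a cut many times, so in the worst case we do not cut, and keep $R=o(\log\log k)$ instead. This restriction is the reason for the smaller gain in Theorem~\ref{thm:main}.

The shape of our clusters is inspired by the cones of \cite{EEST08} and the relaxed Voronoi cells of \cite{Fil19}. The counting of detours and slices in Section~\ref{sec:fail} follows \cite{Fil18}.

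\section{Preliminaries}
Appendix~\ref{app:index} lists the main notation. We assume throughout that $k$ is large enough.

A \emph{terminal partition} divides $V$ into $k$ connected parts with one terminal in each. Its \emph{induced minor} $M$ is obtained by contracting the parts and giving each edge $\{t,t'\}$ the weight $d_G(t,t')$, so that $d_M\ge d_G$. The \emph{stretch} of a pair is $d_M(t,t')/d_G(t,t')$.

Let $D(v)=\min_{t\in K}d_G(v,t)$. For each Steiner vertex $v$ fix a \emph{parent} $p(v)$, the next vertex on a shortest path from $v$ to $K$. Following parents defines the \emph{Voronoi partition}. The \emph{height} of a vertex and the \emph{length} of an edge are
$$\psi(v)=\ln(1+D(v))~,\qquad \ell(u,v)=\frac{w(u,v)}{\mathrm{lm}(e^{\psi(u)},e^{\psi(v)})}~.$$
Here $\mathrm{lm}(x,y)=\frac{x-y}{\ln x-\ln y}$, with $\mathrm{lm}(x,x)=x$, is the logarithmic mean, which lies between $x$ and $y$. It follows that
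\begin{equation}\label{eq:height}
|\psi(u)-\psi(v)|\le\ell(u,v)\qquad\text{and}\qquad\psi(p(v))=\psi(v)-\ell(v,p(v))~.
\end{equation}
From now on ``length'' and ``distance'' refer to $\ell$, whereas ``weight'' and $d_G$ refer to $w$. A path of length $x$ with all heights in $[y,y']$ has weight between $xe^y$ and $xe^{y'}$. We often split a path of length $x$ greedily into at most $x/s+1$ consecutive, vertex-disjoint paths of length at most $s$.

A terminal partition is \emph{local} if $d_G(v,t(v))=O(e^{\psi(v)})$ for every $v$, where $t(v)$ is the terminal in the part of $v$. The Voronoi partition is local. In a local partition,
\begin{equation}\label{eq:hop}
d_M(t(u),t(v))=O(e^{\psi(u)})\qquad\text{for every edge $\{u,v\}$ of length at most }1~.
\end{equation}

\subsection{Exponential Distribution}
Fix a graph and a set of \emph{free} vertices. A path is free if all its vertices are. Let $S(x)$, $x\in[0,1]$, be an increasing, right-continuous family of sets of free vertices. The family is \emph{smooth} if every free path of length at most $s$ that meets $S(x)$ is contained in $S(x+3s)$, whenever $x+3s\le1$. A \emph{draw} from the family is the set $S(\min\{X,1\})$, where $X$ has density $\beta e^{-\beta x}$ on $[0,\infty)$. The draw \emph{threatens} a path if $S(1)$ meets it.

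\begin{lemma}\label{lem:draw}
Consider a draw from a smooth family, and a collection of free paths of length at most $s\le\frac16$. Either the draw meets the collection with probability at most $e^{-\beta/2}$, or, given that it meets the collection, it contains one of the paths with probability at least $1-3\beta s$.
\end{lemma}
\begin{proof}
Let $x_0$ be the least $x$ for which $S(x)$ meets one of the paths. If there is none, or if $x_0>\frac12$, then the first case holds. Otherwise $S(x_0+3s)$ contains that path, and $\Pr[X\ge x_0+3s\mid X\ge x_0]=e^{-3\beta s}$.
\end{proof}

\section{Algorithm}
We begin with a preprocessing step, whose proof is in Appendix~\ref{app:pre}.

\begin{lemma}\label{lem:pre}
Provided that we output a local partition, we may assume that $G$ has $k^{O(1)}$ vertices, that $d_G(t,t')\ge1$ for distinct terminals, and that every edge has length at most $\frac14$. This costs a factor of at most $2$ in the stretch of each pair.
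\end{lemma}

Set $\kappa=\lceil\log_2|V|\rceil=\Theta(\log k)$. The algorithm works in a graph $H$ on the Steiner vertices, in one of two settings.
\begin{description}
\item[Worst-case setting:] $H=G[V\setminus K]$, $J=3$ and $m=\lfloor(\ln\kappa)^{1/4}\rfloor$.
\item[Expected setting:] Pick $\xi\in[0,1)$ uniformly, and call $\lfloor\psi(v)+\xi\rfloor$ the \emph{band} of $v$. Obtain $H$ from $G[V\setminus K]$ by deleting the edges between different bands. Set $J=1$ and $m=\lfloor\sqrt{\kappa/\ln\kappa}\rfloor$.
\end{description}
In both settings let $h=\kappa/m^J$ and $\beta=40h$. Note that $m=o(h)$ and $\kappa=o(h^2)$. Until Section~\ref{sec:dist}, the graph $H$ is fixed and all paths lie in $H$.

A vertex is \emph{covered} once it joins a cluster, and is \emph{free} until then. Every cluster has a \emph{label}, and there is one label for each vertex $r$ of $H$. The \emph{territory} of $r$ consists of the clusters labeled $r$, together with a dummy vertex joined to $r$ by an edge of length $0$. For a set $Y$ of non-free vertices and a free vertex $v$, let $\dist(Y,v)$ be the length of a shortest path from $Y$ to $v$ whose other vertices are currently free. For a label or a set of labels, $\dist$ is measured from the territories.

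\paragraph{Creating clusters.}
The procedure \Carve{} receives a set of \emph{feet}. A foot $f$ is a free vertex adjacent to the territory of a specified label. It comes with an integer \emph{window} $g$ such that $g-1\le\psi(f)<g+2$. All windows in one call are congruent modulo $100$. For each window $g$ in turn we perform two stages.
\begin{enumerate}
\item \emph{Cones.} Go over the feet $f$ of window $g$, skipping those already covered. The \emph{tail} of $f$ is the longest free path $f,p(f),p(p(f)),\dots$ in $H$. For $x\in[0,1]$ put $\lambda=g-10-x$. A free walk starting at a tail vertex $v_0$ is \emph{admissible} if each of its prefixes, of length $y\ge0$ and ending at $v$, satisfies
\begin{equation}\label{eq:cone}
\psi(v_0)+y+\lambda\le2\min\{\psi(v),\,g+4\}~.
\end{equation}
Let $S(x)$ be the union of the admissible walks. A draw from this family is a \emph{cone}. It becomes a new cluster, with the label and window of $f$. The drawn value $\lambda$ is its \emph{plane}, and the lowest tail vertex of height at least $\lambda$ is its \emph{apex}.
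\item \emph{Extensions.} At the start of this stage, for every free $v$, let $\delta(v)$ be its $\dist$ from the cones just created, and set
$$\eta(v)=\min\{\psi(v),g+4\}-g+4~,\qquad\tau(v)=\min\{\delta(v),\eta(v)\}~.$$
For each of these cones $C$ in turn, add to its cluster a draw from the family
$$S(x)=\{v\text{ free}\mid\dist(C,v)\le\tau(v)+x\}~.$$
\end{enumerate}

\paragraph{Growing by one layer.}
The algorithm registers certain free paths as \emph{links}. A new link is split into \emph{pieces} of length at most $2^{-h}$, which have generation $0$. Whenever a draw meets a piece, the piece is replaced by its \emph{children}: the part before its first covered vertex and the part after its last covered vertex, if nonempty. Their generation is larger by one. Thus the current pieces are always free.

A \emph{sweep} consists of $100$ calls to \Carve, one for each residue of the window. The feet are determined just before each call. To \emph{push} a path of length at most $1$ in a sweep, use as a foot the first vertex of its longest free suffix, if that suffix is nonempty. The window is $\lfloor\psi(v)\rfloor$, where $v$ is the last vertex of the path.

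Set $c_0=6400\cdot60$. The procedure $\Grow(A)$ receives a set $A$ of \emph{active} labels, and does the following.
\begin{enumerate}
\item Consider each triple $(r,r',y)$, where $r\in A$, the label $r'\ne r$ is active or owns a cluster, and $y\in\mathbb Z$. Suppose there is a free path of length at most $3c_0$, with ends adjacent to the territories of $r$ and $r'$, and with all heights within $3c_0$ of $y$. Then register one such path as a link.
\item \emph{Select} every piece that has a vertex $v$ with $\dist(A,v)\le61$. Its \emph{guide} is the free part of a shortest path from $A$ to one such $v$. Split each guide into at most $62$ paths of length at most $1$. Also, for every $v$ with $\dist(A,v)\le1$, let $W_v$ be the free part of a shortest path from $A$ to $v$.
\item In sweep $i=1,\dots,62$, push the $i$'th path of every guide.
\item In sweep $63$, take one foot from every remaining descendant of a selected piece, namely the end at which it was last cut. Use the window of the last path of the guide.
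\item In sweep $64$, push all the paths $W_v$.
\end{enumerate}
A foot gets the label of its predecessor on the path from $A$, or, in sweep $63$, of the cluster that cut its piece.

\paragraph{The schedule.}
Algorithm~\ref{alg} decides which labels grow and when. Its parameters are
\begin{gather*}
c_1=100c_0,\qquad b=4m,\qquad L=c_1b,\qquad z=\lceil2\log_2m\rceil,\qquad z_0=4c_0z,\\
\rho_j=12c_0z_0(2L)^j,\qquad\mu_j=2^{hm^j}\qquad(0\le j\le J)~.
\end{gather*}

\begin{algorithm}[ht]
\caption{The schedule}\label{alg}
\begin{algorithmic}[1]
\item[] $\Run_0(A)$:
\STATE Call $\Grow(A)$ $z_0$ times.
\STATE Repeat at most $z$ times: toss a fair coin, return on tails, and call $\Grow(A)$ on heads.
\item[]
\item[] $\Run_j(A)$, for $j\ge1$:
\STATE Give each label of $A$ a fresh supply of $b$ tokens of level $j$.
\STATE Call $\Step_j(A)$ $L$ times.
\item[]
\item[] $\Step_j(B_0)$:
\FOR{$i=1,2,\dots$}
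\STATE Each label of $B_{i-1}$ that has a token of level $j$ joins $B_i$ independently with probability $\mu_{j-1}^{-1/2}$. If it joins, it pays one token.
\STATE If $B_i=\emptyset$, leave the loop. Otherwise call $\Step_j(B_i)$ $c_1$ times.
\ENDFOR
\STATE Call $\Run_{j-1}(B_0)$.
\end{algorithmic}
\end{algorithm}

We call $\Run_J$ on the set of all labels. Afterwards, each cluster joins the part that contains the parent (in $G$) of its apex, and we return the induced minor $M$. However, we \emph{abort}, and use the Voronoi partition instead, as soon as one of the following happens.
\begin{description}
\item[(A1)] $\Run_j(A)$ is called while some free vertex $u$ has more than $\mu_j$ labels $r\in A$ with $\dist(r,u)\le\rho_j$.
\item[(A2)] A piece of generation at least $h$ appears.
\end{description}

\begin{theorem}\label{thm:main}
In the worst-case setting, with probability $1-O(\frac1k)$, all pairs of terminals satisfy
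$$d_M(t,t')\le O\left(\frac{\log k}{\log\log\log k}\right)\cdot d_G(t,t')~.$$
\end{theorem}

\begin{theorem}\label{thm:exp}
In the expected setting, every pair of terminals satisfies
$$\E[d_M(t,t')]\le O\left(\sqrt{\log k\cdot\log\log k}\right)\cdot d_G(t,t')~.$$
\end{theorem}

\section{Covering Properties}
In this section we show that the output is a local terminal partition, bound the speed of the territories from both sides, and show that (A1) is unlikely.

\begin{lemma}\label{lem:carve}
All families used by \Carve{} are smooth. Whatever the outcomes of the draws:
\begin{enumerate}
\item[(a)] A cluster contains its foot, and each of its vertices is joined to the foot by a path of length at most $52$ inside the cluster. Cone vertices have height at least $\lambda$, and extension vertices at least $g-5$.
\item[(b)] A call covers every vertex joined to a foot by a free path of length at most $1$.
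\item[(c)] Whenever a cone is about to be created, if $v$ is free, $\{v,p(v)\}$ is an edge of $H$, and $p(v)$ lies in a cluster of window $g$, then $\psi(v)>g+4$.
\end{enumerate}
\end{lemma}
\begin{proof}
Extending a walk by length $s$ raises the left side of (\ref{eq:cone}) by $s$, and lowers the right side by at most $2s$. Lowering $\lambda$ by $3s$ compensates for both. The function $\tau$ is $1$-Lipschitz along free paths, so the extension families are smooth too.

(a) By (\ref{eq:height}) we have $\psi(v_0)+y\ge\psi(v)$, so (\ref{eq:cone}) implies $\psi(v)\ge\lambda$. The tail from the foot to the apex lies in the cone, and has length at most $13$. An admissible walk starts on this part of the tail, and has length at most $2(g+4-\lambda)\le30$. If $v$ joins an extension, then by the Lipschitz property so does a shortest path from the cone to $v$. Its length is at most $\eta(v)+1\le9$, and $\eta(v)+1\ge0$ gives $\psi(v)\ge g-5$.

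(b) We first claim that the extensions cover every $v$ with $\delta(v)\le\eta(v)$. Take a path realizing $\delta(v)$, from a cone $C$. Since $\eta$ is $1$-Lipschitz, $\tau=\delta$ along this path. Some extension meets the path, because the extension of $C$ takes all of it if no earlier one interferes. Suppose the first to meet it belongs to $C'$, has parameter $x$, and contains the vertex $v'$ of the path. At that time
$$\dist(C',v)\le\tau(v')+x+\delta(v)-\delta(v')=\tau(v)+x~,$$
which proves the claim.

Now take a free path of length at most $1$ from a foot of window $g$ to $v$. By (a), the other windows of the call do not reach its heights. The foot is covered by a cone of window $g$. So if $v$ is still free after the cones, then $\delta(v)\le1\le\eta(v)$.

(c) Suppose $\psi(v)\le g+4$. If $p(v)$ joined a cone while $v$ was free, then appending $v$ to its admissible walk preserves (\ref{eq:cone}), so $v$ joined as well. If $p(v)$ joined the extension of $C$ with parameter $x$, then at that time
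$$\dist(C,v)\le\eta(p(v))+x+\ell(v,p(v))=\eta(v)+x~.$$
So either $v$ joined this extension, or $\delta(v)<\eta(v)$ and $v$ was covered in the same stage by the claim.
\end{proof}

\begin{lemma}\label{lem:grow}
The procedure $\Grow(A)$ is well defined, and all clusters it creates have labels in $A$. Moreover:
\begin{enumerate}
\item[(a)] A vertex that receives the label $r$ had $\dist(r,\cdot)\le c_0$ at the start of the call. For a vertex $u$ that stays free, $\dist(r,u)$ decreases by at most $c_0$ if $r\in A$, and does not decrease otherwise.
\item[(b)] Every vertex with $\dist(A,\cdot)\le1$ is covered.
\item[(c)] Suppose that $\dist(A,u)\le x$ for an integer $x\ge1$, and that from now on only subsets of $A$ are active. Then $u$ is covered after at most $2x$ calls $\Grow(A)$.
\item[(d)] No draw of sweep $64$ threatens a piece.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:carve}(b), pushing a path covers its last vertex. Inductively, every foot is adjacent to the original territory of $A$ or to a cluster created in this call. Also (b) follows. There are $6400$ calls to \Carve, and each extends a territory by less than $60$, which gives (a).

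For (c), take a shortest path from $A$ to $u$. Vertices on it can only receive labels from $A$, so $\dist(A,u)$ never increases. By (b), and since edges have length at most $\frac14$, each $\Grow(A)$ covers $u$ or decreases this distance by at least $\frac34$.

For (d), every selected piece has been met by the end of sweep $62$, and sweep $63$ covers all its descendants. The remaining pieces had $\dist(A,\cdot)>61$ at the start of the call, so sweep $64$ cannot reach them.
\end{proof}

We record three facts about the schedule.
\begin{description}
\item[(S1)] A call to \Run{} or \Step{} on a set $B$ activates only subsets of $B$, and ends with $\Run_0(B)$.
\item[(S2)] $\Run_j(A)$ contains at least $z_0L^j$ calls $\Grow(A)$. In it, each label takes part in at most $L+c_1b=2L$ calls to $\Step_j$, and hence is active at most $2z_0(2L)^j$ times.
\item[(S3)] The total number of calls to all procedures is at most $T=2^{O(m)}$.
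\end{description}
For (S3), let $F(y)$ be the maximal number of calls to $\Step_j$ within one such call, itself included, when its labels have at most $y$ tokens each. Then $F(y)\le1+c_1\sum_{i=1}^yF(y-i)$, so $F(b)\le(c_1+1)^b$.

Set $R=2z_0(2L)^J=O(m^J\log m)$. The first cluster labeled $r$ contains the vertex $r$. Any other cluster labeled $r$ is adjacent to such a cluster from an earlier call to \Carve. So by (S2), any two clusters of one territory are connected through $O(R)$ clusters of that territory.

\begin{lemma}\label{lem:local}
The algorithm outputs a local terminal partition.
\end{lemma}
\begin{proof}
Assume there is no abort. In the last call to \Grow{} all labels are active, and each free vertex is adjacent to its own dummy. So all vertices are covered.

Consider a cluster with window $g$, plane $\lambda$ and apex $a$, where $\{a,p(a)\}$ is an edge of $H$. Let $g'$ and $\lambda'$ be the window and plane of the cluster containing $p(a)$. There are two cases.

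If $\psi(p(a))\ge\lambda$, then $p(a)$ was already covered when the cone was created. Lemma~\ref{lem:carve}(c) gives $g'+4<\psi(a)<g+2$. Hence $g'<g$ and $\lambda'<\lambda$.

Otherwise $\lambda'\le\psi(p(a))<\lambda$, and so $g'\le g$. By (\ref{eq:cone}), a vertex $v$ of the cone is at distance at most $2\psi(v)-\lambda-\psi(a)$ from $a$. Therefore its distance from $p(a)$ is at most
\begin{equation}\label{eq:drift}
2\psi(v)-\lambda-\psi(p(a))\le2\big(\psi(v)-\psi(p(a))\big)~.
\end{equation}

Start at any vertex $v$, and repeatedly move to the apex of the current cluster and then to its parent, until the parent edge is not in $H$. The planes decrease, so this ends. The windows do not increase, and are at most $\psi(v)+11$.

Consider the part of the walk spent in clusters of one window $g$. All moves between these clusters belong to the second case. So every cluster but the first is entered at a height in $[g-11,g-10)$, and hence in its cone. The bounds (\ref{eq:drift}) telescope, and the first and last clusters contribute $O(1)$. Thus this part has length $O(1)$ and weight $O(e^g)$. Summing over $g$, the walk has weight $O(e^{\psi(v)})$.

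The final parent is a terminal or lies in a lower band. In the latter case we continue from it, and the weights over the bands form a geometric series. Hence every cluster is attached to exactly one terminal, and the partition is local.
\end{proof}

\begin{lemma}\label{lem:A1}
The probability of aborting by (A1) is at most $2^{-2\kappa}$.
\end{lemma}
\begin{proof}
The call $\Run_J$ does not abort, as $\mu_J=2^\kappa$. Consider a call $\Step_j(B_0)$ inside a call to $\Run_j$ that passed the test. Let $u$ be free when $\Run_{j-1}(B_0)$ is called.

Each label of $B_0$ lies in $B_{i-1}\setminus B_i$ for some $i\le b+1$, and has been inactive since $B_i$ was sampled. If it is within $\rho_{j-1}$ of $u$ now, then it was so at that time. On the other hand, no label within $\rho_{j-1}$ of $u$ at that time joined $B_i$. Indeed, the calls $\Step_j(B_i)$ contain at least $c_1z_0L^{j-1}\ge2\rho_{j-1}$ calls $\Grow(B_i)$, which would have covered $u$.

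For a given vertex and sampling, the probability that more than $10\kappa\sqrt{\mu_{j-1}}$ labels with tokens are this close, and none is sampled, is at most $e^{-10\kappa}$.

It remains to count labels without tokens. By (S2) and Lemma~\ref{lem:grow}(a), a label that comes within $\rho_{j-1}$ of $u$ was within $\rho_j$ of $u$ when $\Run_j$ began. There are at most $\mu_j$ such labels. Each tosses at most $2L+b$ coins of level $j$ during this run, and we may toss them independently in advance. The probability that $b$ of them succeed is at most
$$\left((2L+b)\mu_{j-1}^{-1/2}\right)^b\le\mu_{j-1}^{-b/4}=1/\mu_j~.$$
So $10\kappa$ of these labels run out of tokens with probability at most $1/(10\kappa)!$.

Take a union bound over the $2^{\kappa+O(m)}$ events above. If none occurs, the number of labels counted in (A1) is at most $(b+1)\cdot10\kappa\sqrt{\mu_{j-1}}+10\kappa\le\mu_{j-1}$.
\end{proof}

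\section{Clustering Analysis}\label{sec:cluster}
We now show that links are sparse, and that few of them suffice to reroute a short path. All counts refer to the execution up to an abort, if there is one.

A link with triple $(r,r',y)$ is \emph{close} to a vertex $u$ if, when it is registered, $u$ is free and the quantities $\dist(r,u)$, $\dist(r',u)$, $|y-\psi(u)|$ are all at most $8c_0$.

\begin{claim}\label{clm:close}
At most $2^{3h}$ links are close to any vertex $u$.
\end{claim}
\begin{proof}
Since $\rho_0\ge2z_0c_0+10c_0$, at the start of each \Grow{} at most $\mu_0=2^h$ active labels are within $10c_0$ of $u$. Suppose that $r'$ owns a cluster and is within $8c_0$ of $u$. Its nearest vertex was covered in an earlier \Grow. At the start of that call, $r'$ was active and within $9c_0$ of $u$. So each \Grow{} offers at most $\mu_0$ choices for $r$, at most $T\mu_0$ for $r'$, and $O(1)$ for $y$. The total is $O(T^2\mu_0^2)\le2^{3h}$.
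\end{proof}

An \emph{interval} is a path $Q$ in $H$ of length at most $\frac12$, chosen before the execution. Let $u$ and $v$ be its ends. A call to \Grow{} is a \emph{suffix event} if it shortens the longest free suffix of $Q$. Let $v_i$ be the last covered vertex of $Q$ after the $i$'th suffix event. Define prefix events and vertices $u_i$ symmetrically. If there is no abort, we obtain a sequence
$$u,\dots,u_2,u_1,v_1,v_2,\dots,v~.$$

Any two consecutive vertices in it either have the same label, or have labels joined by a link that is close to $u$ or $v$. Indeed, $u_1$ and $v_1$ are covered in the same call, at whose start $Q$ is free. By Lemma~\ref{lem:grow}(a), their territories are then joined by a free walk of length at most $2c_0+\frac12$ that meets $Q$. So a link with $y=\lfloor\psi(u)\rfloor$ is registered for them. Likewise, at the start of the call that covers $v_{i+1}$, the part of $Q$ after $v_i$ is free, and the label of $v_{i+1}$ is active and within $c_0$ of it. The prefix is symmetric.

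After removing cycles from the sequence of labels, we get a sequence of distinct oriented links, which we call the \emph{route} of $Q$. All heights on these links are $\psi(u)\pm O(1)$. Denote their number by $\Lambda_Q$, and set $\Lambda_Q=0$ in case of an abort.

\begin{lemma}\label{lem:links}
Always $\Lambda_Q=O(m^2)$. Moreover, $\E[\Lambda_Q]=O(1)$.
\end{lemma}
\begin{proof}
By symmetry it suffices to count the suffix events. Say that a call $\Run_0(A)$ is \emph{near} if, after its first $z_0$ calls to \Grow, $v$ is free and $\dist(A,v)\le2c_0z=z_0/2$.

We claim that there are $O(m^2)$ near calls. Consider the last one and its ancestors in the recursion tree. There are $O(m)$ ancestors, since each nested \Step{} of the same level costs a token. The children of an ancestor form at most $b+1$ groups, each consisting of consecutive calls on one set $B$. Every earlier near call lies in a completed child of an ancestor. By Lemma~\ref{lem:grow}(c), any subsequent $\Run_0(B)$ in the same group would cover $v$. So by (S1), this near call is the last $\Run_0$ of the last completed child of its group. The claim follows.

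If a suffix event leaves $v$ free, then $v$ is within $\frac12$ of an active label, and another \Grow{} in the same $\Run_0$ would cover it. Hence all suffix events but at most two are the last \Grow{} of their $\Run_0$ and leave $v$ free. By Lemma~\ref{lem:grow}(a), such a $\Run_0$ is near. This proves the first bound.

For the second, consider a suffix event that leaves $v$ free and is the $i$'th \Grow{} of its $\Run_0$. If $i<z_0+z$, then given the past, another \Grow{} follows with probability at least $\frac12$. So the expected number of these events is at most $2$. If $i=z_0+z$, then the call is near and all its $z$ coins are heads. Nearness is determined before these coins are tossed, so the expected number of such events is $O(m^2)\cdot2^{-z}=O(1)$.
\end{proof}

\section{Bounding the Number of Failures}\label{sec:fail}
A draw fails when it meets a short path without containing it. We first bound the failures on single pieces, and then along a whole route.

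\subsection{Pieces}
Up to an abort, each link has $O(2^{2h})$ pieces in total, over all generations.

\begin{claim}\label{clm:threat}
Every piece is threatened by at most $2^{6h}$ draws during its lifetime.
\end{claim}
\begin{proof}
Let $u$ be a vertex of the piece. By Lemma~\ref{lem:grow}(d), the foot of a threatening draw lies on a selected piece or on its guide. By Lemma~\ref{lem:carve}(a), that selected piece is joined to $u$ by a path of length at most $200$, which was free at the start of the current \Grow. The path was then also free when the link of the selected piece was registered. So that link is close to $u$.

There are at most $2^{3h}$ such links, with $O(2^{2h})$ pieces each. A piece accounts for $O(1)$ feet in each \Grow, and a foot for at most two draws. The total is $O(T\cdot2^{5h})\le2^{6h}$.
\end{proof}

\begin{lemma}\label{lem:A2}
The probability of aborting by (A2) is at most $2^{-2\kappa}$.
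\end{lemma}
\begin{proof}
A piece is met only once. By Lemma~\ref{lem:draw} and Claim~\ref{clm:threat}, given the history up to its creation, it has a child with probability at most $3\beta2^{-h}+2^{6h}e^{-20h}\le2^{-h/2}$. There are $2^{O(\kappa)}$ pieces of generation $0$, and a piece has at most two children. So (A2) has probability at most $2^{O(\kappa)}(2\cdot2^{-h/2})^h$. This suffices, as $\kappa=o(h^2)$.
\end{proof}

\subsection{Concentration}
Fix an interval $Q$. Number the links close to either of its ends in order of registration. There are at most $2^{3h+1}$ of them. The route of $Q$ depends on the draws, so we first analyze a fixed sequence $I$ of $y$ distinct numbers, each with an orientation. For $y\ge1$ there are at most $2^{4hy}$ such sequences.

Lay out the links of $I$ in a row, in the order of $I$. The place of each link is filled when it is registered. Its positions are then \emph{open}, unless the place lies inside an earlier detour, in which case they belong to that detour. When a draw covers open positions, the stretch of the row from the first of them to the last is a \emph{detour}, and all its positions are closed. Both ends of a detour lie in one cluster. Let $N_I$ be the number of detours created.

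By induction, the open positions always form a union of current pieces. In particular they are free. Let $N_Q$ be $N_I$ for the sequence $I$ describing the route of $Q$, and set $N_Q=0$ in case of an abort.

\begin{lemma}\label{lem:conc}
There is a constant $c$ such that, for all $1\le\theta\le h$ and $x\ge0$,
$$\Pr\left[N_Q>c\,\Lambda_Q\,h\,e^{3\theta}+x\right]\le e^{-\theta x}~.$$
\end{lemma}
\begin{proof}
Fix a sequence $I$ of length $y\ge1$. Set $s=e^{-3\theta}/(6\beta)$, and split each link into segments of length at most $s$. There are at most $\sigma=y(3c_0/s+1)=O(yhe^{3\theta})$ segments. A \emph{slice} is a maximal run of open positions within one segment.

A detour that contains a whole slice is a \emph{success}, and decreases the number of slices by at least one. Any other detour is a \emph{failure}, and increases it by at most one. Let $N$ and $Z$ be the current numbers of detours and slices, and let $Z_0\le\sigma$ count the slices added at registrations so far. The quantity
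$$\Phi=\exp\big(\theta N+2\theta(Z-Z_0)\big)$$
starts at $1$ and is unchanged by registrations. A success multiplies it by at most $e^{-\theta}$, and a failure by at most $e^{3\theta}$.

Apply Lemma~\ref{lem:draw} to a draw and the current slices. In the second case of that lemma, given that a detour is created, the expected factor is at most $e^{-\theta}+3\beta se^{3\theta}\le1$. In the first case the expected factor is at most $1+e^{3\theta-20h}\le1+e^{-17h}$, and it equals $1$ unless the draw threatens a piece of a link of $I$. By Claim~\ref{clm:threat}, at most $y\cdot O(2^{2h})\cdot2^{6h}\le2^{12h}$ draws do so. Hence at the end $\E[\Phi]\le(1+e^{-17h})^{2^{12h}}\le2$. By Markov's inequality,
$$\Pr[N_I>2\sigma+4hy+x]\le2e^{-4hy}e^{-\theta x}~.$$
The lemma follows by a union bound over $I$, since $\sum_{y\ge1}2^{4hy}\cdot2e^{-4hy}\le1$.
\end{proof}

\section{Bounding the Distortion}\label{sec:dist}
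\begin{lemma}\label{lem:cost}
Suppose there is no abort, and let $Q$ be an interval with ends $u,v$. Then
$$d_M(t(u),t(v))\le O(e^{\psi(u)})\cdot\big(N_Q+(\Lambda_Q+1)\cdot R\cdot\Xi\big)~,$$
where $\Xi=e^{O(R)}$ in the worst-case setting, and $\Xi=1$ in the expected setting.
\end{lemma}
\begin{proof}
At the end no position on the route is open. A new detour has open ends, so it contains every earlier detour that it meets. Hence the maximal detours partition the row.

Consider two consecutive maximal detours. If they meet inside a link, then their clusters are equal or adjacent. Otherwise they meet between two consecutive links. Both clusters then belong to, or are adjacent to, the territory common to these links, and we connect them through $O(R)$ of its clusters. (If a link ends next to the dummy of $r$, then its end is the vertex $r$. This vertex is labeled $r$, as $r$ owns a cluster.) In the same way we connect $u$ to the first link and the last link to $v$, or $u$ to $v$ if the route is empty.

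We obtain a walk through at most $N_Q$ clusters of height $\psi(u)\pm O(1)$, and through $O(R)$ clusters in each of at most $\Lambda_Q+1$ territories. Each of these territories contains a vertex of $Q$, so its heights are at most $\psi(u)+O(R)$. In the expected setting it lies in the band of $u$. Now apply Lemma~\ref{lem:local} and (\ref{eq:hop}).
\end{proof}

By the triangle inequality, it suffices to consider terminals $t,t'$ joined by a shortest path with no other terminal on it. Let $\Delta=d_G(t,t')\ge1$. Split the interior of the path greedily into a family $\mathcal Q$ of paths of length at most $\frac12$, and let $u_Q$ be the first vertex of $Q$. Every $Q$ but the last, together with the edge after it, has length more than $\frac12$, and thus weight $\Omega(e^{\psi(u_Q)})$. The last one has height $O(1)$. Therefore
\begin{equation}\label{eq:sum}
\sum_{Q\in\mathcal Q}e^{\psi(u_Q)}=O(\Delta)~.
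\end{equation}
By (\ref{eq:hop}), the edges between consecutive members of $\mathcal Q$, and the edges at $t$ and $t'$, contribute $O(\Delta)$ to $d_M(t,t')$. By Lemmas~\ref{lem:A1} and~\ref{lem:A2}, the probability of an abort is at most $2^{-\kappa}\le\frac1k$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
All members of $\mathcal Q$ are intervals, and over all pairs there are at most $2^{3\kappa}$ of them. Apply Lemma~\ref{lem:conc} with $\theta=\frac16\ln m$ and $x=4\kappa/\theta$, and use Lemma~\ref{lem:links}. With probability $1-O(\frac1k)$ there is no abort, and all these intervals satisfy
$$N_Q=O\left(m^2\cdot\frac{\kappa}{m^3}\cdot\sqrt m+\frac\kappa{\ln m}\right)=O\left(\frac{\kappa}{\ln\ln\kappa}\right)~.$$
Moreover $R=O(m^3\log m)=o(\ln\kappa)$, so $(\Lambda_Q+1)R\,\Xi=\kappa^{o(1)}$. By Lemma~\ref{lem:cost} and (\ref{eq:sum}), $d_M(t,t')=O(\kappa/\ln\ln\kappa)\cdot\Delta$.
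\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
By (\ref{eq:height}), an edge $e$ joins different bands with probability at most $\ell(e)$. So deleting these edges breaks each member of $\mathcal Q$ into at most $\frac32$ intervals in expectation. Each deleted edge is paid for by (\ref{eq:hop}).

Fix $\xi$, and let $Q$ be one of the resulting intervals. By Lemma~\ref{lem:links}, and Lemma~\ref{lem:conc} with $\theta=1$,
$$\E\big[N_Q+(\Lambda_Q+1)R\big]=O(h+R)=O\left(\frac\kappa m+m\log m\right)=O\left(\sqrt{\kappa\ln\kappa}\right)~.$$
By Lemma~\ref{lem:cost} and (\ref{eq:sum}), the executions without an abort contribute $O(\sqrt{\kappa\ln\kappa})\cdot\Delta$ to $\E[d_M(t,t')]$. A local partition has stretch $O(k)$ (see Appendix~\ref{app:pre}), so aborts contribute $O(\Delta)$.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:pre}}\label{app:pre}
We first note that if $d_G(t,t')\ge1$ for all distinct terminals, then a local partition has stretch $O(k)$. Indeed, on a shortest $t$--$t'$ path of weight $\Delta$ we have $e^\psi\le2\Delta$. So $t$ and $t'$ are connected in $M$ by edges of weight $O(\Delta)$, and fewer than $k$ of them suffice.

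Krauthgamer, Nguyen and Zondiner \cite{KNZ14} showed that every weighted graph with $k$ terminals has a weighted minor on $n=O(k^4)$ vertices that contains the terminals and preserves $d_G$ between them exactly. Replace $G$ by this minor.

Next, sort the distinct edge weights. Whenever two consecutive ones have ratio greater than $n^3$, divide all the larger weights by a common factor, making this ratio $n^3$. Then scale so that the least weight is $1$, and call the new weights $w'$. These gaps divide the edges into groups. On group $i$ we have $w=s_iw'$, where $s_1\le s_2\le\cdots$.

Fix terminals $t,t'$, and let $i$ be least such that the groups up to $i$ connect them. Every $t$--$t'$ path has an edge from a group of index at least $i$, and such edges carry at least half of its $w'$-weight. So $d_{G,w}(t,t')\ge\frac12s_i\,d_{G,w'}(t,t')$. Now suppose that the pair has stretch $O(k)$ under $w'$. Each edge on its shortest path in the minor then weighs less than any edge of group $i+1$, so it is realized by a path in the groups up to $i$. Hence $d_{M,w}(t,t')\le s_i\,d_{M,w'}(t,t')$. The stretch under $w$ is therefore at most twice the stretch under $w'$.

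Finally, all weights $w'$ lie in $[1,n^{3n^2}]$. A point inside an edge, at weight $x$ from the nearer endpoint, has $D\ge x$. So we can subdivide each edge geometrically into $O(n^2\log n)$ edges of length at most $\frac14$. A terminal partition of the subdivided graph restricts to a terminal partition of the graph before subdivision, with the same induced minor. \qed

\section{Index}\label{app:index}
\begin{description}\setlength{\itemsep}{0pt}
\item[$\psi$, $\ell$, $p(v)$:] height, length, and parent.
\item[$\kappa$, $J$, $m$, $h$:] $|V|\le2^\kappa$; the schedule has $J$ levels; $h=\kappa/m^J$.
\item[$\beta$:] rate of the exponential distribution, $40h$.
\item[$\dist(r,u)$:] distance from the territory of $r$ to $u$ through free vertices.
\item[$c_0$:] bound on the advance of a territory in one \Grow.
\item[$\mu_j$, $\rho_j$:] when $\Run_j$ starts, at most $\mu_j$ of its labels are within $\rho_j$ of a free vertex.
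\item[$R$, $T$:] bounds on the number of times a label is active, and on the total number of calls.
\item[$\Lambda_Q$, $N_Q$:] numbers of links and of detours on the route of $Q$.
\end{description}

\end{document}
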